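# Smooth isometric embeddings in dimension n(n+3)/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth Riemannian $n$-manifold has a smooth isometric embedding in $\mathbb R^{n(n+3)/2}$. This lowers Günther's dimension in Nash's theorem by $\max(n,5)$. We also prove, for closed manifolds, Gromov's conjecture that the metric-inducing operator is open on an open dense set of maps into $\mathbb R^q$ whenever $q>n(n+1)/2$.

## 1. Results

Manifolds are second countable, without boundary, and of dimension $n\ge2$. Smooth means $C^\infty$. Put $s_n=n(n+1)/2$, and let $Q(f)=df\cdot df$ be the tensor induced by $f:M\to\mathbb R^q$. The map $f$ is *strictly short* for a metric $g$ if $g-Q(f)$ is positive definite.

### Previous results

Nash [N2] proved that every smooth Riemannian $n$-manifold embeds smoothly and isometrically in some $\mathbb R^q$. The least $q$ that works for all of them is at least $s_n$ [GR]. The best general upper bounds known to me are Gromov's $s_n+2n+3$ [G1, 3.1.7] and Günther's
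$$\max(s_n+2n,\ s_n+n+5)$$
[Gü]. Both use *free* maps, whose first and second partial derivatives are linearly independent. General position gives freeness only for $q\ge s_n+2n$.

Compact surfaces embed in $\mathbb R^5$ [G1, 3.2.4], and closed surfaces were recently shown to immerse in $\mathbb R^4$ [O]. The recent higher-dimensional work [L, YW] concerns the local problem.

Gromov [G2] also conjectured that, for $q>s_n$, the operator $Q$ is open on an open dense set of maps; I use the formulation in [DL]. De Leo [DL] proved this among maps of full 2-rank when $q\ge s_n+n-\sqrt{n/2}+1/2$.

### New results

**Theorem A.** *Every smooth Riemannian $n$-manifold $(M,g)$, compact or not, has a smooth isometric embedding in $\mathbb R^{s_n+n}=\mathbb R^{n(n+3)/2}$.*

*Moreover, let $q\ge s_n+n$, let $f_0:M\to\mathbb R^q$ be a smooth strictly short embedding, and let $\eta_0$ be a positive continuous function on $M$. Then there is a smooth isometric embedding $f$ with $|f-f_0|<\eta_0$.*

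**Theorem B.** *Let $M$ be closed and $q\ge s_n+1$. Then $Q$ is an open map, in the $C^\infty$ topologies, on an open dense subset of $C^\infty(M,\mathbb R^q)$.*

| $n$ | 3 | 4 | 5 | 10 |
|---|---|---|---|---|
| Günther | 14 | 19 | 25 | 75 |
| Theorem A | 9 | 14 | 20 | 65 |
| Lower bound $s_n$ | 6 | 10 | 15 | 55 |

For $n=2$, Theorem A embeds every surface in $\mathbb R^5$, including the hyperbolic plane. As a bound for all surfaces this is optimal, since the round projective plane does not embed isometrically in $\mathbb R^4$ [GR, Appendix 4]. For $n\ge3$, I do not determine the optimal dimension.

### Method and credit

Section 5 uses a descending induction like that of Brivadis, Gauthier, Sacchelli and Serres [BGSS]. In control theory one often assumes that a system is observable for every input, although this is not generic. They instead perturb the feedback, keeping it stabilizing, so that the inputs actually used are observable. They show that the conditions for failure have rank, with respect to the perturbation, larger than the dimension of the state space. They then apply transversality by descending induction over strata.

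Here freeness plays the role of uniform observability, and the phase of a corrugation plays the role of an input. Before each corrugation we perturb the map, keeping its metric exactly fixed, so that this one phase is nonsingular. Section 5 proves the required rank bound and carries out the descending induction.

The analysis builds on the corrugations of Nash and Kuiper [N1, K] and on Günther's high-order expansions [Gü]. The term "good covector", and exact correction by an infinite sequence of oscillations whose accuracy increases in blocks, appear for surfaces in [O]. The versions needed here are proved in full.

## 2. Good covectors

Write $q=s_n+p$ with $p\ge1$. The second fundamental form of an immersion $f$ at $x$ is a linear map $h:S^2T_xM\to N_x$, where $\dim N_x=s_{n-1}+p$.

A nonzero covector $\xi$ is **good** if $h$ is injective on
$$S^2\ker\xi=\{\sigma\in S^2T_xM:\sigma\xi=0\},$$
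and **bad** otherwise. An immersion is **regular** if it has a good covector at every point.

In coordinates $(y_1,\dots,y_{n-1},t)$, the subscripts $a,b,t$ on a map denote derivatives in $y_a,y_b,t$. The covector $dt$ is good exactly when the $s_n$ vectors
$$f_a,\qquad f_t,\qquad f_{ab}\quad(a\le b)$$
are linearly independent. Goodness and regularity are open conditions on 2-jets. Goodness of $dt+\sum c_a\,dy_a$ is the nonvanishing of some minor, polynomial in $c$. So the good covectors of a regular immersion are dense in each cotangent space.

**Lemma 1.** *Regular immersions are open and dense in the strong $C^\infty$ topology. If a map is already regular on a compact set, the approximation can leave it unchanged there.*

*Proof.* Non-regular 2-jets form a closed set that is semialgebraic in charts. By Thom's transversality theorem, it suffices to show that its codimension exceeds $n$. Non-immersive jets have codimension $q-n+1>n$.

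For an immersive non-regular jet, fix a basis $\xi_1,\dots,\xi_n$ of covectors and choose $0\ne\sigma_j\in\ker h$ with $\sigma_j\xi_j=0$.

If the $\sigma_j$ are independent, they impose $n(s_{n-1}+p)$ conditions on $h$. Their lines depend on $n(s_{n-1}-1)$ parameters. This gives codimension at least $n(p+1)$.

Otherwise, after rescaling, $\sigma_l=\sum_{j\in I}\sigma_j$, where $l\notin I$ and the summands are independent. The equation $(\sum_I\sigma_j)\xi_l=0$ has rank at least $n-1$, since $\sigma_j\xi_l$ can be any vector in $\ker\xi_j$. Up to a common factor, such tuples therefore depend on at most $|I|s_{n-1}-n$ parameters. They impose $|I|(s_{n-1}+p)$ conditions on $h$. This gives codimension at least $n+|I|p$. ∎

A **patch** $(B,t,\varphi)$ consists of a smoothly embedded closed ball $\bar B$, coordinates $(y,t)$ near it, and a function $\varphi$ equal to $\psi e^{-1/\rho}$ on $B$ and to zero elsewhere. Here $\psi$ is smooth and positive on $\bar B$, and $\rho$ is a smooth boundary defining function with $0<\rho\le1$ on $B$. The patch is *good for $f$* if $dt$ is good on $\bar B$.

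**Lemma 2.** *Every Riemannian metric $H$ is a locally finite sum $\sum\varphi_l^2dt_l^2$ over patches. The patches come in groups of $s_n$ with a common ball, on which the $dt_l^2$ form a basis of the symmetric tensors. They can be chosen good for a given regular immersion.*

*Proof.* At a point, $H$ is a positive combination of $s_n$ squares forming a basis. Indeed, this holds for one positive form, and hence for all by a linear change of variables. The property survives small changes of the covectors, so they can be chosen good.

Extend them as differentials of linear coordinate functions. Independence, positivity and goodness persist on a small closed ball. Take a locally finite cover by such balls, and multiply the local decompositions by the partition of unity
$$\chi_B=e^{-2/\rho_B}\Big/\sum_{B'}e^{-2/\rho_{B'}}.\qquad∎$$

**Conventions for Sections 3–5.** The manifold $M$ is closed, and $\|\cdot\|_m$ is the $C^m$ norm.

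In Lemma 4 and Proposition 5, maps and tensors may also depend on a parameter $z$ in an open subset $Z$ of a fixed Euclidean space. In that case the derivatives $\partial_x^\alpha\partial_z^\beta$ with $|\beta|\le1$ are required to be continuous and bounded, and **every norm and bound includes these first $z$-derivatives**. The product and chain rule estimates are unchanged. No constant depends on $Z$.

## 3. One corrugation, to arbitrary order

For a $2\pi$-periodic function of $\theta$, a prime denotes $\partial_\theta$ and $\langle\cdot\rangle$ denotes the mean. We identify $\mathbb R^2$ with $\mathbb C$, keeping the real scalar product.

**Lemma 3.** *Let $d\in\{1,2\}$. For $y$ in a given bounded set, there are smooth periodic mean-zero functions $\Gamma,\Omega_0,\dots,\Omega_{n-1}$ of $(y,\theta)$, with values in $\mathbb R^d$, such that $\Gamma$ is odd in $\theta$ and*
$$\langle|\Gamma'|^2\rangle=1,\quad \langle\Gamma'\cdot\Omega_j'\rangle=\delta_{j0},\quad \langle\partial_a\Gamma\cdot\Omega_j'\rangle=\delta_{ja},\quad \langle\Gamma\cdot\Omega_j'\rangle=0.$$
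*If $d=2$, the first two identities hold without taking means, and also $\langle i\Gamma\cdot\Omega_j'\rangle=0$.*

*Proof.* Pairings with finitely many independent functions can be prescribed, smoothly in $y$, by inverting their Gram matrix.

For $d=1$, take
$$\Gamma=c(y)\Big(\sin\theta+\sum_a y_a\sin(a+1)\theta\Big),$$
with $c>0$ chosen to give the first identity. The functions $1,\Gamma',\Gamma,\partial_a\Gamma$ are independent, which gives the $\Omega_j'$.

For $d=2$, put
$$\vartheta=c(y)\cos\theta+\eta\sum_a y_a\cos(2a+1)\theta.$$
Since $\vartheta(\theta+\pi)=-\vartheta(\theta)$, we have $\langle\sin\vartheta\rangle=0$. For small $\eta>0$, the implicit function theorem gives $c(y)$, near a simple zero of the Bessel function $J_0$, with $\langle\cos\vartheta\rangle=0$. Let $\Gamma$ be the odd primitive of $e^{i\vartheta}$.

Seek $\Omega_j'=\delta_{j0}\Gamma'+\omega_j\,i\Gamma'$ with $\omega_j$ real. We must prescribe its pairings with $1,i,\Gamma,i\Gamma,\partial_a\Gamma$. It suffices to show that no nontrivial real combination of these functions is everywhere orthogonal to $i\Gamma'$. Suppose that
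$$c_0+\alpha\Gamma+\beta\,i\Gamma+\sum_a\mu_a\partial_a\Gamma=u(\theta)\Gamma',$$
where $c_0\in\mathbb C$ and the other coefficients are real. Differentiation gives
$$u'=\alpha,\qquad u\vartheta'=\beta+\sum_a\mu_a\partial_a\vartheta.$$
Periodicity forces $\alpha=0$, so $u$ is constant. In the second equation the left side is odd and the right side is even. Both therefore vanish. Since $\vartheta$ is nonconstant and $1,\partial_a\vartheta$ are independent, all the coefficients vanish. ∎

Fix a patch and $d$ auxiliary smooth fields $e_1,\dots,e_d:\bar B\to\mathbb R^q$. Form the matrix
$$\mathcal F(f)=(f_a,\ f_t,\ f_{ab},\ e_1,\dots,e_d).$$
Call $f$ **$\kappa$-adapted** if, on $\bar B$, the least singular value of this matrix is at least $1/\kappa$ and $\|\mathcal F(f)\|_0\le\kappa$.

Let $O$ be the span of $f_a,f_t,f_{ab}$. Let $\Pi$ be its orthogonal complement in the column space of $\mathcal F(f)$. Gram–Schmidt gives an orthonormal frame identifying $\Pi$ with $\mathbb R^d$.

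**Lemma 4.** *Fix also $\kappa$, an integer $K\ge1$, and constants $(C_m)$. Let*
$$\Lambda\ge2,\qquad 0<\varepsilon\le\Lambda^{-16},\qquad 0<\delta\le1,$$
*with $\delta\le\varepsilon$ if $d=1$. Suppose that $f$ is $\kappa$-adapted, that $S$ is a symmetric tensor, and that on $\bar B$*
$$\|\mathcal F(f)\|_m+\|S\|_m\le C_m\Lambda^m\qquad(m\ge0).$$
*Then there is a smooth $W$, supported in $\bar B$, with*
$$\|W\|_m\le C'_m\,\delta\varepsilon^{1-m},\tag{1}$$
$$\|Q(f+W)-Q(f)-\delta^2\varphi^2(dt^2+\varepsilon^2S)\|_0\le C'\varepsilon^K.\tag{2}$$
*If $d=2$, there is also a section $v$ of $\Pi$, with $|v|=\delta\varphi$, such that*
$$|W_a|+|W_{ab}|+|W_t-v|\le C'\varepsilon^{1/2}.\tag{3}$$
*The constants $C',C'_m$ are independent of $f,S,\Lambda,\varepsilon,\delta$.*

*Proof.* Put $A=\delta\varphi$. For a function $u(x,\theta)$ on $B\times S^1$, write $u\in\mathcal T$ if all its derivatives satisfy
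$$|\partial_x^\alpha\partial_\theta^j u|\le C\Lambda^{|\alpha|}\rho^{-C},$$
where $C$ depends only on $\alpha,j$ and the fixed data. Smooth functions of $\mathcal F(f)$ belong to $\mathcal T$. So do $S$ and the first derivatives of $\log\varphi$. Define
$$\mathcal M=\{u\in A\mathcal T:\ \langle u\rangle\in A^2\mathcal T\}.$$
Then
$$\partial_x\mathcal M\subset\Lambda\mathcal M,\qquad \mathcal M\cdot\mathcal M\subset A^2\mathcal T\subset\mathcal M.$$
The class $\mathcal M$ is stable under $\partial_\theta$, taking means, taking mean-zero primitives of mean-zero functions, and multiplication by $\theta$-independent elements of $\mathcal T$. Its elements extend smoothly by zero outside $B$. A mean-zero element of $A^2\mathcal T$ lies in $\delta\mathcal M$.

We will substitute $\theta=t/\varepsilon$, so put $D_a=\partial_a$ and $D_t=\partial_t+\varepsilon^{-1}\partial_\theta$. For $F(x,\theta)$, define
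$$R=DF\cdot DF-Q(f)-A^2(dt^2+\varepsilon^2S),\qquad \mathcal E(F)=(R_{ab},\,R_{at},\,\varepsilon R_{tt}).$$

*Step 1: the first approximation.* Let $\gamma=A\Gamma$, regarded as a section of $\Pi$. For $F=f+\varepsilon\gamma$ we have, modulo $\varepsilon^2\Lambda^2\mathcal M$,
$$R_{ab}\equiv-2\varepsilon f_{ab}\cdot\gamma=0,\qquad \varepsilon R_{tt}\equiv\varepsilon A^2(|\Gamma'|^2-1)\equiv0,$$
$$R_{at}\equiv\varepsilon\,(f_a\cdot\gamma_t+f_t\cdot\gamma_a+\gamma_a\cdot\gamma').$$
For $d=1$, the $tt$ congruence uses $\delta\le\varepsilon$.

The last bracket is odd in $\theta$, so it has mean zero. It therefore equals $-f_a\cdot\tau_0'$ for some $\tau_0\in\Lambda\mathcal M$ with values in $\operatorname{span}(f_b)$. Then
$$\mathcal E(f+\varepsilon\gamma+\varepsilon^2\tau_0)\in\varepsilon^2\Lambda^2\mathcal M.$$

*Step 2: the linear problem.* For $w$ orthogonal to all $f_a$, set
$$T_aw=f_a\cdot w_t+f_t\cdot w_a+\gamma_a\cdot w'+\gamma'\cdot w_a,$$
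$$\mathcal L(w,\tau)=\big(-2f_{ab}\cdot w,\ \ T_aw+f_a\cdot\tau',\ \ 2(f_t+\gamma')\cdot w'\big).$$
Given $G=(G_{ab},G_{at},G_{tt})\in\mathcal M$, we find $w,\tau\in\Lambda^2\mathcal M$ with
$$\mathcal L(w,\tau)-G\in\varepsilon\Lambda\mathcal M.\tag{4}$$

First define $w^0\in\mathcal M$, with values in $O$, by
$$f_a\cdot w^0=0,\qquad -2f_{ab}\cdot w^0=G_{ab},\qquad 2f_t\cdot w^0=\partial_\theta^{-1}(G_{tt}-\langle G_{tt}\rangle).$$
Put $c_0=\langle G_{tt}\rangle$ and $c_a=\langle G_{at}-T_aw^0\rangle$. These lie in $\Lambda A^2\mathcal T$. Hence the mean-zero section
$$w^1=\frac1{2A}\sum_{j=0}^{n-1}c_j\Omega_j$$
of $\Pi$ lies in $\Lambda\mathcal M$. Let $w=w^0+w^1$. The $ab$ equations hold exactly.

The $\Pi$-component of $\gamma_a$ is $A\partial_a\Gamma$ plus $\theta$-independent multiples of $\Gamma$ and, if $d=2$, of $i\Gamma$. Integration by parts and Lemma 3 give
$$\langle T_aw^1\rangle=2\langle\gamma_a\cdot (w^1)'\rangle-\partial_a\langle\gamma\cdot (w^1)'\rangle=c_a.$$
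Thus $G_{at}-T_aw$ has mean zero. We solve the $at$ equations exactly by taking $\tau$ in $\operatorname{span}(f_b)$ with $f_a\cdot\tau'=G_{at}-T_aw$ and $\langle\tau\rangle=0$.

Finally,
$$2(f_t+\gamma')\cdot w'-G_{tt}=\sum_jc_j(\Gamma'\cdot\Omega_j'-\delta_{j0}).$$
This vanishes if $d=2$. If $d=1$, it is a mean-zero element of $\Lambda A^2\mathcal T$, so it lies in $\varepsilon\Lambda\mathcal M$. This proves (4).

*Step 3: finite iteration.* Suppose that $F=f+\varepsilon\gamma+V$ satisfies
$$V\in\varepsilon^2\Lambda^4\mathcal M,\qquad \mathcal E(F)\in\eta\mathcal M,\qquad \eta\le\varepsilon^2\Lambda^2.$$
Step 1 provides such an $F$. Apply the linear construction of Step 2 to $G=-\mathcal E(F)$, and put $X=w+\varepsilon\tau\in\eta\Lambda^2\mathcal M$.

Expand $\mathcal E(F+X)-\mathcal E(F)-\mathcal L(w,\tau)$, using $f_a\cdot w=f_a\cdot w'=0$. Each remaining term has at most two $x$-derivatives falling on $\gamma,V,w,\tau$. It is of one of two kinds:

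- A positive power of $\varepsilon$ times a derivative of $f$ or $\gamma$, paired with a derivative of $w$ or $\tau$. Such a term lies in $\varepsilon\eta\Lambda^4\mathcal M$.
- A power $\varepsilon^j$, with $j\ge-1$, times a derivative of $V$ or $X$, paired with a derivative of $X$. Such a term lies in $\varepsilon\eta\Lambda^8\mathcal M$.

Since $\varepsilon\Lambda^8\le\varepsilon^{1/2}$, we obtain $\mathcal E(F+X)\in\varepsilon^{1/2}\eta\mathcal M$. Also $V+X\in\varepsilon^2\Lambda^4\mathcal M$, so the step can be repeated.

After $2K$ steps, $R\in\varepsilon^K\mathcal M$. Set $W(x)=(\varepsilon\gamma+V)(x,t/\varepsilon)$ and $v(x)=\gamma'(x,t/\varepsilon)$. The bounds on $\gamma,V,R$ give (1)–(3). ∎

## 4. Exact solutions

Fix patches $(B_l,t_l,\varphi_l)$, $1\le l\le L$, whose open balls cover $M$, with one auxiliary field on each. Put $H=\sum\varphi_l^2dt_l^2$. This tensor need not be positive definite. Here "adapted" means adapted for every patch.

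**Proposition 5.** *Given $\kappa$ and $r\ge2$, there are integers $k\ge r$ and $m_0$ such that the following holds for all sufficiently large $\lambda$, with $\delta=\lambda^{-k}$. Let $f$ be a smooth $\kappa$-adapted map and $g$ a smooth symmetric tensor, with*
$$\|f\|_m,\ \|g\|_m\le\lambda^m\quad(1\le m\le m_0),\qquad \|Q(f)+\delta^2H-g\|_0\le\delta^3.\tag{5}$$
*Then there is a smooth $\hat f$ with $Q(\hat f)=g$ and $\|\hat f-f\|_r\le\delta^{1/2}$.*

*Proof.* Put $\beta=5\cdot16^L$. For any integer $k\ge4\beta r$, let $m_0=m_0(k)=6\beta(k+1)+5$.

*One round.* Suppose that $f$ is $2\kappa$-adapted and satisfies (5), and that $\lambda$ exceeds a threshold $\lambda(k)$. Constants may depend on $k$, but not on $f,g,\lambda$. Choose $k_+\in\{k,k+1\}$ and set
$$\lambda_+=\lambda^{2\beta},\qquad \delta_+=\lambda_+^{-k_+},\qquad \tilde\delta^2=\delta^2-\delta_+^2,\qquad R=Q(f)+\delta^2H-g.$$

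We use the standard linear smoothing operators in $x$ [N2]. For $m\ge j$ they satisfy
$$\|\mathcal S_\ell u\|_m\le C\ell^{j-m}\|u\|_j,\qquad \|u-\mathcal S_\ell u\|_j\le C\ell^{m-j}\|u\|_m.$$
Let $\tilde f,\tilde R$ be the smoothings of $f,R$ with $\ell=\lambda^{-2}$. Since $\|R\|_{m_0-1}\le C\lambda^{m_0+1}$,
$$\|f-\tilde f\|_2+\|R-\tilde R\|_0\le C\lambda^{4-m_0}.\tag{6}$$
For all $m\ge0$ and all patches we also have
$$\|\mathcal F(\tilde f)\|_m\le C_m\lambda^{5m},\qquad \|\tilde R\|_m\le C_m\delta^3\lambda^{2m}.$$
For $m\ge1$ the first bound follows from $\|f\|_1\le\lambda$. For $m=0$ it follows from adaptedness and (6).

Define $\Lambda_1=\lambda^5$, $\varepsilon_l=\Lambda_l^{-16}$ and $\Lambda_{l+1}=\varepsilon_l^{-1}$. Then $\varepsilon_L=\lambda^{-\beta}$ and $\delta\le\varepsilon_L^2$. For $l=1,\dots,L$, apply Lemma 4 to $\tilde f+W_1+\dots+W_{l-1}$ on the $l$th patch. Use $d=1$, $K=m_0$, the parameters $\Lambda_l,\varepsilon_l,\tilde\delta$, and
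$$S_l=-\frac{\tilde R}{\tilde\delta^2\varepsilon_l^2\sum_j\varphi_j^2}.$$
Call the result $W_l$. The hypotheses hold inductively, with $3\kappa$ in place of $\kappa$, because $\|S_l\|_m\le C_m\lambda^{2m}$ and (1) gives $\|W_l\|_{m+2}\le C_m\varepsilon_l\Lambda_{l+1}^m$.

For $W=\sum W_l$, summing (2) gives
$$Q(\tilde f+W)-Q(\tilde f)=\tilde\delta^2H-\tilde R+O(\lambda^{-m_0}).$$
Replacing $\tilde f$ by $f$ changes the left side by $O(\|f-\tilde f\|_1\|W\|_1)$. So, by (6), the map $f_+=f+W$ satisfies
$$\|Q(f_+)+\delta_+^2H-g\|_0\le C\lambda^{4-m_0}\le\delta_+^3.\tag{7}$$
After enlarging $\lambda(k)$ to absorb finitely many constants, (1) also gives
$$\|W\|_m\le\lambda^{\beta m+1-k}\qquad(m\le m_0(k+1)).\tag{8}$$

*Infinitely many rounds.* Start with $k=4\beta r$. If $k_+=k$, then (7) and (8) reproduce (5) for $f_+,\lambda_+,\delta_+$.

Repeat with the same $k$, starting from a map $f_*$. By (8),
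$$\|f_+\|_m\le\|f_*\|_m+2\lambda^{\beta m}\qquad(1\le m\le m_0(k+1)),$$
where $\lambda$ is the current value. Eventually this bound and $\|g\|_m$ are at most $\lambda_+^m$ throughout that range, and $\lambda_+\ge\lambda(k+1)$. In that round choose $k_+=k+1$. Continuing in this way makes $k$ tend to infinity.

For $m\le k/(4\beta)$, estimate (8) gives $\|W\|_m\le\delta^{2/3}$. The sum of these bounds over all rounds is at most the square root of the initial $\delta$. Hence all the maps remain $2\kappa$-adapted, and they converge in every norm. By (7), the limit induces $g$. ∎

**Proof of Theorem B.** By Lemma 1 it suffices to prove openness at a regular immersion $f$. Decompose $H=Q(f)$ into patches good for $f$. On each ball choose a unit auxiliary field orthogonal to $O$; this is possible because $p\ge1$.

The maps $F=\sqrt{1-\delta^2}\,f$ are uniformly adapted for small $\delta$, and $Q(F)+\delta^2H=Q(f)$. Given $r$, fix a large $\lambda$ in Proposition 5. Every smooth $g$ with $\|g-Q(f)\|_{m_0}\le\delta^3$ is then induced by a smooth map within $2\delta^{1/2}$ of $f$ in $C^r$. Since $r$ is arbitrary and $\delta$ can be arbitrarily small, $Q$ is open at $f$. ∎

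**Proposition 6.** *Let $p\ge2$ and $r\ge2$. Let $f$ be regular, and let $(B,t,\varphi)$ be good for $f$. There is a sequence of regular immersions $\hat f$ with*
$$Q(\hat f)=Q(f)+\varphi^2dt^2$$
*that converges to $f$ uniformly on $M$ and in $C^r$ on $M\setminus B$. The component of $d\hat f-df$ tangent to $f$ tends uniformly to zero.*

*Proof.* Choose good patches covering $M$ as follows. The first has the coordinates $(y,t)$ and a slightly larger ball $B_1\supset\bar B$. The other closed balls are disjoint from $\bar B$.

On $\bar B_1$ choose orthonormal fields $e_1,e_2$ orthogonal to $O$, and use $e_1$ as the auxiliary field for Proposition 5. On the other balls choose auxiliary fields as in the proof of Theorem B. The matrices
$$(f_a,\ f_t+v,\ f_{ab},\ e_1),\qquad v\in\operatorname{span}(e_1,e_2),\quad |v|\le\max\varphi,\tag{9}$$
form a compact family of injective matrices. Choose $\kappa$ so that these, and the matrices $\mathcal F(f)$ of the other patches, satisfy the adaptedness bounds with constant $\kappa/2$. Let $H,k,m_0$ be as in Proposition 5.

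Let $\varepsilon\to0$ along a sequence, and put $\lambda=1/\varepsilon$ and $\delta=\varepsilon^k$. Openness at $f$ provides maps $f^\varepsilon\to f$ in $C^\infty$ with
$$Q(f^\varepsilon)=Q(f)-\delta^2H.$$
Apply Lemma 4 to $f^\varepsilon$ on the given patch, with $d=2$, the fields $e_1,e_2$, amplitude factor $1$, $\Lambda=2$, $S=0$ and $K=3k+1$.

Put $F=f^\varepsilon+W$. By (3), its matrix on the first patch approaches the family (9). On the other patches $F=f^\varepsilon$. So $F$ is eventually $\kappa$-adapted. By (1) and (2), it satisfies (5) with $g=Q(f)+\varphi^2dt^2$.

Proposition 5 gives $\hat f$ with $Q(\hat f)=g$ and $\|\hat f-F\|_r\to0$. This map is eventually $2\kappa$-adapted, hence regular. The convergence statements follow from (1), (3) and the support of $W$. ∎

## 5. Making a prescribed covector field good

Proposition 6 controls only the phase it uses. The next phase may become bad, and we must repair this without changing the metric. In this section $p\ge n$.

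### The rank bound

Let $h:S^2T\to N$ be linear, where $\dim T=n$ and $N$ is Euclidean of dimension $s_{n-1}+p$. Assume that $h$ has a good covector, and let $\xi$ be a bad one. Put
$$E=\ker h,\qquad E_\xi=E\cap S^2\ker\xi,\qquad N_0=(\operatorname{im}h)^\perp,\qquad N_\zeta=h(S^2\ker\zeta)^\perp.$$
Let $\pi_0,\pi_\xi$ be the orthogonal projections onto $N_0,N_\xi$. Define
$$\mathcal V=\operatorname{span}\{\nu\otimes\zeta^2:\ \zeta\text{ good},\ \nu\in N_\zeta\}\subset\operatorname{Hom}(S^2T,N).$$

**Lemma 7.** *The linear map*
$$\Psi:\mathcal V\to\operatorname{Hom}(E_\xi,N_\xi)\oplus\operatorname{Hom}(E,N_0),\qquad \Psi(\dot h)=(\pi_\xi\dot h|_{E_\xi},\ \pi_0\dot h|_E),$$
*has rank at least $p+1$.*

*Proof.* Choose $0\ne\sigma\in E_\xi$. The map $\Psi_\sigma(\dot h)=\pi_\xi\dot h(\sigma)$ on $\mathcal V$ factors through $\Psi$. Its image contains $\pi_\xi N_\zeta$ for every $\zeta$ in the dense open set $\mathcal G$ of good covectors with $\sigma(\zeta,\zeta)\ne0$.

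For $\zeta\in\mathcal G$ we have $\dim N_\zeta=p$. As $\zeta\to\xi$, every limit of unit vectors of $N_\zeta$ lies in $N_\xi$. So $\pi_\xi$ is injective on $N_\zeta$ for $\zeta$ near $\xi$, and $\operatorname{rank}\Psi_\sigma\ge p$. We gain one more dimension in each of two cases.

*Case $\dim E\ge2$.* Here $\dim N_0=p-n+\dim E>0$. The space $N_0$ lies in every $N_\zeta$, and squares of good covectors span $S^2T^*$. Hence $N_0\otimes S^2T^*\subset\mathcal V$.

Choose $0\ne\nu\in N_0$ and a form $\omega\in S^2T^*$ with $\omega(\sigma)=0$ and $\omega|_E\ne0$. Then $\nu\otimes\omega$ lies in $\ker\Psi_\sigma$ but not in $\ker\Psi$. Thus $\operatorname{rank}\Psi\ge p+1$.

*Case $E=\mathbb R\sigma$.* We show that the spaces $N_\zeta$, $\zeta\in\mathcal G$, span $N$. A vector orthogonal to all of them has the form $h(\tau)$, where $\tau\in\mathbb R\sigma+S^2\ker\zeta$ for every $\zeta\in\mathcal G$. Therefore $\tau\zeta\wedge\sigma\zeta$ vanishes identically in $\zeta$.

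Diagonalize $\sigma$, with entries $\sigma_j$ and $\sigma_1\ne0$. Then
$$\sigma_1\zeta_1(\tau\zeta)_j=\sigma_j\zeta_j(\tau\zeta)_1.$$
If another $\sigma_j$ is nonzero, then $\zeta_1$ divides $(\tau\zeta)_1$, and these identities give $\tau\in\mathbb R\sigma$. Otherwise $(\tau\zeta)_j=0$ for $j>1$, and symmetry of $\tau$ gives the same conclusion.

So $h(\tau)=0$. It follows that $\Psi_\sigma$ maps onto $N_\xi$, which has dimension $p+1$. ∎

### Families with a fixed metric

The next lemma realizes the directions in $\mathcal V$, up to a small error, by deformations that preserve the metric exactly.

**Lemma 8.** *Let $f$ be regular and $r\ge3$. Take finitely many good patches with phases $t_l$, and smooth sections $\nu_l$ of $N_{dt_l}$ compactly supported in their balls. For large $\lambda$ there is a family of smooth maps $f^z$, indexed by $z=(z_l)$ in a ball $Z_\lambda$ of a complex vector space, such that:*

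1. *$Q(f^z)=Q(f)$, and $j^2f^z(x)$ is $C^1$ in $(x,z)$.*
2. *$f^z\to f$ in $C^r$ as $\lambda\to\infty$.*
3. *In a unit direction $\dot z$, the derivative of $j^1f^z$ is $o(1)$, and the derivative of the coordinate Hessian of $f^z$ is*
$$-\sum_l\operatorname{Re}(\dot z_le^{i\lambda t_l})\,\nu_l\otimes dt_l^2+o(1).$$

*The limits are uniform in $x$ and $z$.*

*Proof.* Let $Q'$ be the linearization of $Q$ at $f$, extended complex-linearly. In one of the patches, the components of $e^{-i\lambda t}Q'(e^{i\lambda t}u)$ are
$$(Q'u)_{ab},\qquad i\lambda f_a\cdot u+(Q'u)_{at},\qquad 2i\lambda f_t\cdot u+(Q'u)_{tt},$$
where
$$(Q'u)_{ab}=\partial_a(f_b\cdot u)+\partial_b(f_a\cdot u)-2f_{ab}\cdot u.$$
Start with $u^0=\nu$, which is orthogonal to $O$. Define $u^{j+1}\in O\otimes\mathbb C$ by
$$f_a\cdot u^{j+1}=i(Q'u^j)_{at},\qquad 2f_t\cdot u^{j+1}=i(Q'u^j)_{tt},\qquad (Q'u^{j+1})_{ab}=0.$$
The last condition prescribes $f_{ab}\cdot u^{j+1}$, so goodness gives a unique solution. The compactly supported field
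$$v=\lambda^{-2}e^{i\lambda t}\sum_{j=0}^K\lambda^{-j}u^j$$
satisfies $\|Q'v\|_0=O(\lambda^{-K-2})$ and $\|v\|_m=O(\lambda^{m-2})$. Its Hessian is $-e^{i\lambda t}\nu\otimes dt^2+O(\lambda^{-1})$.

Construct such a field $v_l$ for each $l$. Use Proposition 5, with parameters, for a good decomposition of $H=Q(f)$ and the family
$$F^z=\sqrt{1-\delta^2}\,f+\operatorname{Re}\sum_lz_lv_l,\qquad |z|<\delta^4.$$
The leading Hessians do not depend on $K$. We can therefore fix $\kappa$ first, obtain $k$ from Proposition 5, and then take $K=3k$ and $\lambda$ large. Including first $z$-derivatives,
$$\|Q(F^z)+\delta^2H-Q(f)\|_0=O(\lambda^{-K-2}+\delta^4)\le\delta^3.$$
The other bounds in (5) follow from those on $v_l$.

Proposition 5 gives $f^z$ with $Q(f^z)=Q(f)$. The difference $f^z-F^z$ and its first $z$-derivatives are at most $\delta^{1/2}$ in $C^r$. Since also $\delta^4\lambda^{r-2}\to0$, all three assertions follow. ∎

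### The descending induction

**Proposition 9.** *Let $f$ be regular, and let $\xi$ be a nowhere-zero smooth 1-form near a compact set $D$. For every $r\ge3$, there are regular immersions $\hat f$, arbitrarily $C^r$-close to $f$, such that $Q(\hat f)=Q(f)$ and $\xi$ is good on $D$.*

*Proof.* For an immersive 2-jet, put $\mu=\dim E+\dim E_\xi$ if $\xi$ is bad, and $\mu=0$ otherwise. This integer is upper semicontinuous. Suppose that its maximum along $j^2f(D)$ is $\mu_0>0$. It suffices to lower the maximum by an arbitrarily small perturbation preserving $Q(f)$.

Let $X\subset D$ be the compact set where the maximum is attained, and fix $x_0\in X$. Near $j^2f(x_0)$, choose smooth frames of $TM$, $\ker\xi$ and the normal space. For each of the maps $h|_{S^2\ker\xi}$ and $h$, split the source and target using its kernel and image at this jet. Take the Schur complement of the resulting invertible block.

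The two Schur complements define a smooth map $\Phi$ on a neighbourhood in jet space, with two properties:

- It vanishes at every nearby jet with $\mu\ge\mu_0$. Indeed, neither kernel dimension can increase, so both must be unchanged.
- Its derivative at $j^2f(x_0)$ in the Hessian directions $\mathcal V$ is $\Psi$.

By Lemma 7, there are $n+1$ components of $\Phi$ and $n+1$ tensors $\nu_l\otimes\zeta_l^2$, with $\zeta_l$ good and $\nu_l\in N_{\zeta_l}$, for which the Jacobian is invertible. Keep only these components.

Extend $\zeta_l$ to the phase differential $dt_l$ of a good patch, and $\nu_l$ to a compactly supported section of $N_{dt_l}$. The Jacobian stays uniformly invertible along $j^2f$ over the closure of a small neighbourhood $U$ of $x_0$.

Cover $X$ by finitely many such $U$, and apply Lemma 8 to all the pairs $(t_l,\nu_l)$. At a given point $x$, the direction $\dot z_l=-e^{-i\lambda t_l(x)}$, with the other entries zero, varies the 2-jet by $\nu_l\otimes dt_l^2+o(1)$. For large $\lambda$, each map
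$$U\times Z_\lambda\to\mathbb R^{n+1},\qquad (x,z)\mapsto\Phi(j^2f^z(x)),$$
is therefore a $C^1$ submersion. Its zero set is empty or a $C^1$ manifold of dimension $\dim_{\mathbb R}Z_\lambda-1$. Its projection to $Z_\lambda$ has measure zero.

Choose $z$ outside these finitely many projections. Then $\mu<\mu_0$ for $f^z$ on every $U$. On the compact remainder of $D$, the same inequality holds for large $\lambda$ by upper semicontinuity. Finitely many repetitions give $\mu=0$ on $D$. ∎

## 6. Proof of Theorem A

Now $M$ is arbitrary and $q\ge s_n+n$. In particular $p\ge2$ and $q\ge2n+1$.

**The starting map.** A strictly short embedding exists. By Whitney's theorem, choose a proper embedding in $\mathbb R^q$, and translate and scale it so that it avoids the closed unit ball. Compose it with
$$v\mapsto c(|v|)\,v/|v|,\qquad c>0,\quad c'<0.$$
This radial map is an embedding, and its derivative has norm at most $\max(c,|c'|)$. By properness, $c$ and $c'$ can be made small enough on each shell for the composite to be strictly short.

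Strictly short embeddings are open in the strong topology. By Lemma 1, we may therefore assume that $f_0$ is regular.

**One step.** Let $f$ be a regular embedding and $(B,t,\varphi)$ any patch. Let $D\supset\bar B$ be compact. Fix a compact domain $D'$, with smooth and possibly empty boundary, containing $D$ in its interior.

We claim that, for any $r\ge3$ and $0<\eta<1$, there is a regular embedding $\hat f$, equal to $f$ outside $D'$, such that:

- **(a)** $Q(\hat f)=Q(f)+\varphi^2dt^2+R$, where $R=0$ on $D$ and $|R|\le\eta$;
- **(b)** $|\hat f-f|\le\eta$ and $\|\hat f-f\|_{C^r(M\setminus B)}\le\eta$;
- **(c)** $|\hat f(x)-\hat f(x')|\ge(1-\eta)|f(x)-f(x')|$ for all $x,x'$.

Regard $D'$ as part of its double, a closed manifold. By Lemma 1, $f|_{D'}$ extends to a regular immersion of the double. Apply Proposition 9 to make $dt$ good on $\bar B$, and then apply Proposition 6.

Multiply the total change by a fixed cutoff that equals $1$ near $D$ and is supported in the interior of $D'$. The change is arbitrarily $C^r$-small outside $B$. This gives regularity, (a) and (b).

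To prove (c), let $P_x$ be the orthogonal projection onto $df(T_xM)$. By (a), $d\hat f$ is bounded near $D'$ independently of the accuracy of the construction. The tangential component of $d\hat f-df$ is arbitrarily small. Within distance $\ell$ of a point $x\in D'$, therefore,
$$|P_x\,d\hat f-df|\le C\ell+o(1).$$
Integration along short geodesics proves (c) for these pairs, once $\ell$ is fixed small enough.

For the other pairs with $x\in D'$, the distance $|f(x)-f(x')|$ has a positive lower bound, because $f$ is an embedding. Uniform closeness then gives (c). Pairs outside $D'$ are unchanged. Finally, (c) implies that the immersion $\hat f$ is an embedding. This proves the claim.

**Iteration.** By Lemma 2, write
$$g-Q(f_0)=\sum_{l\ge1}\varphi_l^2dt_l^2.$$
We construct regular embeddings $f_j$ with
$$g-Q(f_j)=\sum_{l>j}\varphi_l^2dt_l^2,\tag{10}$$
allowing the positive factors $\psi_l$ of the unused patches to change.

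At step $j$, apply the claim to $f_{j-1}$ and the $j$th patch, with $r=j+2$, a tolerance $\eta_j$, and $D=\bar B_1\cup\dots\cup\bar B_j$. The error $R$ has compact support and vanishes on every ball used so far. In the sum $R=\sum_B\chi_BR$, only finitely many terms are nonzero, and they belong to entirely unused groups of patches.

Expand $R$ in the basis $dt_l^2$ of each such group. For small $\eta_j$, subtracting these terms changes the factors $\psi_l^2$ while keeping them positive. This restores (10).

Take the $\eta_j$ so small that $\sum\eta_j<1/2$ and $|f_j-f_{j-1}|<2^{-j-1}\eta_0$. If $M$ is compact, the process ends after finitely many steps. Otherwise, each compact set meets only finitely many balls, so (b) gives convergence in $C^\infty$ on compact sets.

In both cases the resulting smooth map $f$ satisfies $Q(f)=g$ by (10), and $|f-f_0|<\eta_0$. By (c),
$$|f(x)-f(x')|\ge\tfrac12|f_0(x)-f_0(x')|,$$
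so $f$ is an embedding. ∎

## References

- **[BGSS]** L. Brivadis, J.-P. Gauthier, L. Sacchelli, U. Serres, *Avoiding observability singularities in output feedback bilinear systems*, arXiv preprint, 2019.
- **[DL]** R. De Leo, *Proof of a Gromov conjecture on the infinitesimal invertibility of the metric inducing operators*, arXiv:1711.01709.
- **[G1]** M. Gromov, *Partial Differential Relations*, Springer, 1986.
- **[G2]** M. Gromov, *Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems*, Bull. Amer. Math. Soc. 54 (2017), 173–245.
- **[GR]** M. Gromov, V. Rokhlin, *Embeddings and immersions in Riemannian geometry*, Uspekhi Mat. Nauk 25:5 (1970), 3–62.
- **[Gü]** M. Günther, *Zum Einbettungssatz von J. Nash*, Math. Nachr. 144 (1989), 165–187; *Isometric embeddings of Riemannian manifolds*, Proc. ICM Kyoto 1990, 1137–1143.
- **[K]** N. Kuiper, *On $C^1$-isometric imbeddings I, II*, Indag. Math. 17 (1955).
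- **[L]** Z. Long, *Smooth local isometric embeddings in dimension four*, arXiv:2611.10598.
- **[N1]** J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954), 383–396.
- **[N2]** J. Nash, *The imbedding problem for Riemannian manifolds*, Ann. of Math. 63 (1956), 20–63.
- **[O]** OpenAI, *Smooth isometric immersions of closed surfaces into Euclidean four-space*, preprint, September 2026, github.com/openai/math.
- **[YW]** W. Yang, Y. Wang, *Smooth local isometric and conformal embeddings in optimal dimension*, hexagon:2610.00378, 2026 (as cited in [L]).
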